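# Ergodic or coboundary: real extensions of typical locally Hamiltonian flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frączek and Ulcigrai proved that, for almost every minimal locally Hamiltonian flow with non-degenerate saddles, the real extension defined by an observable in a certain subspace of codimension $g$ is ergodic or reducible. We prove this dichotomy for all observables of mean zero. We also prove an ergodic-or-coboundary dichotomy in the presence of saddle loops and perfect saddles of any multiplicity. In particular, the ergodicity conjecture of Berk, Frączek and Trujillo holds for almost every flow. A main step is that, over almost every interval exchange, every mean-zero cocycle that is constant on the exchanged intervals is ergodic or a coboundary.

## 1. Introduction

Let $\psi_t$ be a smooth flow preserving a smooth area $\mu$ on a closed orientable surface $M$ of genus $g\ge1$. As in [BFT], we assume that its fixed points are isolated, its saddle connections are loops, and each saddle $\sigma$ is *perfect*. This means that, in some chart, $d\mu=V\,dx\,dy$ and the Hamiltonian is $\operatorname{Im}z^{m_\sigma}$. Non-degenerate saddles have $m_\sigma=2$.

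"Almost every flow" refers to the Katok fundamental class. As in [FU, BFT], it means that the interval exchange transformations (IETs) arising as return maps belong to a set of full measure.

For a minimal component $M'$ and an observable $f$, consider
$$\Phi^f_t(x,y)=\Big(\psi_tx,\ y+\int_0^tf(\psi_sx)\,ds\Big)\qquad\text{on }M'\times\mathbb R .$$
This flow can be ergodic for $\mu\times\mathrm{Leb}$ only if $\int_{M'}f\,d\mu=0$.

### Previous results

Frączek and Ulcigrai [FU, Theorem 1.2] treat almost every minimal flow with non-degenerate saddles. They assume that $f\in C^{2+\epsilon}$ lies in the common kernel $\mathcal K$ of $g$ invariant distributions $D_1,\dots,D_g$. Then $\Phi^f$ is reducible if $f$ vanishes at all saddles, and ergodic otherwise.

Berk, Frączek and Trujillo [BFT] allow perfect saddles. They use the local distributions $\mathfrak C^k_{\sigma,\ell}(f)$, $0\le k\le m_\sigma-2$, coming from work of Frączek and Kim. Here $\ell$ is a chain of sectors of $M'$ at $\sigma$ linked by saddle loops (see §6). For a non-degenerate saddle these distributions are non-zero multiples of $f(\sigma)$. In [BFT, §2] it is conjectured that $\Phi^f$ is ergodic when

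- all $D_i(f)$ vanish,
- all $\mathfrak C^k_{\sigma,\ell}(f)$ with $k<m_\sigma-2$ vanish, and
- some $\mathfrak C^{m_\sigma-2}_{\sigma,\ell}(f)$ is non-zero.

This is proved there for typical flows without saddle loops, and for typical flows of hyperelliptic type with one saddle. The hypotheses of both papers exclude polynomial deviations of ergodic integrals.

Other ergodicity results for singular cocycles concern rotations [FL] or cocycles with a symmetry [BTU, BFT]. Cocycles with non-zero sum of jumps were treated over self-similar IETs [CF] and symmetric IETs [BTW]. For step cocycles, Chaika–Robertson [CR] and Argentieri–Berk–Trujillo [ABT] prove ergodicity when the cocycle has generically placed *additional* discontinuities. Without such discontinuities, there are ergodic examples [CF] and non-ergodic examples [FU14] over exceptional IETs.

### New results

Let $m$ be the largest $m_\sigma$ in $M'$, with $m=2$ if there are no saddles.

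**Theorem A.** *For almost every flow as above, every minimal component $M'$, and every $f\in C^m(M)$ with $\int_{M'}f\,d\mu=0$, the following hold.*

1. *Either $\Phi^f$ is ergodic, or there is a measurable $u$ with $\int_0^tf(\psi_sx)\,ds=u(x)-u(\psi_tx)$ for almost every $x\in M'$.*
2. *If some $\mathfrak C^k_{\sigma,\ell}(f)\neq0$, then $\Phi^f$ is ergodic. Here $f\in C^{m-1}$ suffices.*

Part 2 proves the conjecture of [BFT] for almost every flow, with its two vanishing hypotheses replaced by mean zero. In the ergodic case, Hopf's ratio theorem shows that the whole ergodic integral, and not only its error term, is equidistributed on $\mathbb R$. In the setting of [FU] we obtain a complete classification.

**Corollary.** *For almost every minimal flow with non-degenerate saddles and every mean-zero $f\in C^{2+\epsilon}(M)$, the extension $\Phi^f$ is reducible if $f\in\mathcal K$ and $f$ vanishes at all saddles. In every other case it is ergodic.*

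These results follow from two theorems on skew products $T_\varphi(x,y)=(Tx,y+\varphi(x))$. Here $T$ is an irreducible IET of $I=[0,1)$, exchanging $d$ intervals $I_\alpha=[l_\alpha,r_\alpha)$ of lengths $\lambda_\alpha$. We identify $h\in\mathbb R^d$ with the *step cocycle* equal to $h_\alpha$ on $I_\alpha$.

**Theorem B.** *For almost every $T$ and every step cocycle $h$ of mean zero, $T_h$ is ergodic unless $h$ lies in the stable space of the Rauzy–Veech cocycle. In that case its Birkhoff sums are uniformly bounded.*

Put $\xi_0(s)=-\ln s$ and $\xi_\tau(s)=s^{-\tau}$ for $0<\tau<1$. Call $\varphi$ a *power-log cocycle* if it is bounded near $0$ and $1$ and, on each $I_\alpha$,
$$\varphi(x)=\varphi_0(x)+\sum_\tau\big(C^+_{\alpha,\tau}\xi_\tau(x-l_\alpha)+C^-_{\alpha,\tau}\xi_\tau(r_\alpha-x)\big).$$
The sum is finite, and $\varphi_0$ is absolutely continuous on each $I_\alpha$.

**Theorem C.** *For almost every $T$, if a mean-zero power-log cocycle $\varphi$ is unbounded, or is bounded with $\int\varphi'\ne0$, then $T_\varphi$ is ergodic.*

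Our proofs do not use tightness of Birkhoff sums. For Theorem C we find returns at geometrically good scales, an idea used in [CR, ABT], and then use analyticity. For Theorem B we follow Shmerkin's strategy for Bernoulli convolutions [Sh]. We split the law of a Birkhoff sum into a factor with Fourier decay and a factor of full entropy. The first is handled by an Erdős–Kahane argument, as in Bufetov–Solomyak [BS]. The second needs an analogue of Hochman's theorem [H], which we prove by a form of the variance summation method of Kittle–Kogler [KK].

**Notation.** We write $S_n\varphi=\sum_{i<n}\varphi\circ T^i$ and $\log=\log_2$. Vectors carry the sup norm and matrices the operator norm. The set of interior endpoints of the $I_\alpha$ is $D$. We always assume that $\lambda$ is rationally independent and that $T$ is uniquely ergodic. In particular, $T$ satisfies Keane's condition.

## 2. Renormalization

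Fix a Rauzy class. Choose a Rauzy loop $\gamma_0$ whose substitution $\zeta$ has the following property: all words $\zeta(\alpha)$ begin with the same letter and contain every letter at least twice. Any long enough initial loop of a typical Rauzy path will do. Put $\gamma=\gamma_0^3$. Let $\Delta$ be the set of normalized length vectors whose path begins with $\gamma$. It is relatively compact in the open simplex.

The first return map of Rauzy–Veech renormalization to $\Delta$ has countably many full projective branches, with uniformly bounded distortion for all iterates. It preserves a mixing probability measure whose density is bounded above and below [V, AF]. We take its $q$-th power, with $q$ chosen below.

The natural extension of this power is an ergodic shift $G$ on sequences $\omega=(\omega_k)_{k\in\mathbb Z}$. The symbols with $k\ge1$ determine $\lambda=\lambda(\omega)$, and $\omega_k$ determines a matrix $B_k\in SL(d,\mathbb Z)$. Put
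$$Q_{j,k}=B_k\cdots B_{j+1},\qquad Q_k=Q_{0,k},\qquad \mathcal P_k=\sigma(\omega_i:i\le k).$$
We use the following standard facts.

**(R1)** Given $\mathcal P_k$, the vector $\lambda(G^k\omega)$ has a conditional density bounded by a constant. This follows from bounded distortion.

**(R2)** The functions $\log\|B_1^{\pm1}\|$ are integrable. There is an Oseledets splitting
$$\mathbb R^d=E_1\oplus\dots\oplus E_g\oplus E_0\oplus E_s .$$
Here $g$ is the genus of the Rauzy class, the lines $E_1,\dots,E_g$ have exponents $\chi_1>\dots>\chi_g>0$, the space $E_0$ has exponent zero, and $E_s$ is the stable space [Z, F, AV]. The summands other than $E_1$ span $\lambda^\perp$.

**(R3)** The boundary operator $\partial$ is a linear map with kernel $E_1\oplus\dots\oplus E_g\oplus E_s$, and $|\partial B_kv|=|\partial v|$ (see [FU, §3.1]).

At level $k$, the interval $I$ is partitioned into towers over intervals $I^{(k)}_\alpha\subset I^{(k)}$ of lengths $\lambda^{(k)}_\alpha$. Let $S(k)\varphi$ be the function on $I^{(k)}$ obtained by summing $\varphi$ along these towers. For a step cocycle, $S(k)h=Q_kh$. The largest height is $\|Q_k\|$. Hence
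$$\lambda^{(k)}_\alpha\asymp\|Q_k\|^{-1},\qquad\text{and all heights at level $k+1$ are at least }4\|Q_k\|. \tag{1}$$

For $q\geq|\gamma|$, each step begins with $\gamma$, so $B_k=B_k'B_\gamma$. Call the intermediate level $k-\frac12$, and let $b_k$ be the smallest entry of $B'_k$. We fix $q$ so large that $b_k\geq1$ and, if $g\ge2$,
$$\mathbb E\log b_1>\chi_2. \tag{2}$$
This is possible because any $|\gamma|$ consecutive first returns have a positive matrix. Thus $b_1$ is at least the norm of a product of $q-3|\gamma|$ consecutive return matrices, which gives $\mathbb E\log b_1\ge(1-3|\gamma|/q)\chi_1$. The ratio $\chi_2/\chi_1<1$ does not depend on $q$.

Almost every IET eventually enters $\Delta$. In §§2–4 we regard this entry as one extra initial step, which changes only constants. The lemmas of this section hold for almost every $T$.

**Lemma 1.** *Suppose $t_k/k\to\chi>0$ and $t_k-t_{k-1}\le\log\|B_k\|$. For $a\in\mathbb N$, put $k(a)=\min\{k:t_k\ge a\}$. For each $\eta>0$ there is $\delta>0$ such that, if $A\subset\mathbb N$ has upper density less than $\delta$, then $\{a:k(a)\in A\}$ has upper density less than $\eta$.*

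*Proof.* We have $k(a)\sim a/\chi$, and each value $k\geq1$ is taken at most $1+\log\|B_k\|$ times. By integrability and the ergodic theorem, the indices with $\|B_k\|>K$ contribute arbitrarily small density when $K$ is large. The remaining indices in $A$ contribute at most $\delta(1+\log K)/\chi$. ∎

Call a function *tame* if it is the sum of a function of bounded variation and a function that is $C^1$ inside each $I_\alpha$ with derivative $O(\operatorname{dist}(x,\partial I_\alpha)^{-1-\tau})$, for some $\tau\in(0,1)$. Power-log cocycles are tame.

**Lemma 2.** *If $\phi$ is tame and has mean zero, then $\|\max_{n\le N}|S_n\phi|\|_1=O(N^\theta)$ for some $\theta<1$. Moreover, $\|S(k)\phi\|_{L^1(I^{(k)})}$ decays exponentially.*

*Proof.* First let $\phi$ have bounded variation. Replacing it by its averages on the floors of level $j$ changes each sum along a level-$j$ tower by at most $\operatorname{Var}\phi$. The new tower sums form a vector $v$ with $|v|\le\|Q_j\|\operatorname{Var}\phi$ and $Q_j^{-1}v\in\lambda^\perp$. Thus
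$$\|S(k)\phi\|_\infty\le\big(\|Q_{j,k}\|+\|Q_k|_{\lambda^\perp}\|\,\|Q_j^{-1}\|\,\|Q_j\|\big)\operatorname{Var}\phi .$$
By (1), $\|Q_{j,k}\|\asymp\|Q_k\|/\|Q_j\|$. Taking $j=\lfloor\varepsilon k\rfloor$ with $\varepsilon$ small gives the bound $C\|Q_k\|^{\theta_0}\operatorname{Var}\phi$, with $\theta_0<1$. Cutting orbits into towers of height $N^{1/2+o(1)}$ then gives $\max_{n\le N}|S_n\phi|\le CN^{\theta_1}\operatorname{Var}\phi$, with $\theta_1<1$.

In general, truncate $\phi$ at distance $r$ from the endpoints. This writes it as a sum of two mean-zero functions, one with variation $O(1/r)$ and the other with $L^1$ norm $O(r^{1-\tau})$. The two quantities in the lemma are therefore
$$O(N^{\theta_1}/r+Nr^{1-\tau})\qquad\text{and}\qquad O(\|Q_k\|^{\theta_0-1}/r+r^{1-\tau}).$$
Take $r$ to be a small negative power of $N$ or of $\|Q_k\|$, respectively. ∎

The next lemma is a version of the correction argument of [MMY, FU].

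**Lemma 3.** *Every $h\in E_s$ has uniformly bounded Birkhoff sums. If $\varphi$ is absolutely continuous on each $I_\alpha$, and $\varphi'$ is tame with mean zero, then $\varphi-h$ has uniformly bounded Birkhoff sums for some step cocycle $h$.*

*Proof.* The usual decomposition of orbits into towers [MMY, §2.2.3] gives
$$\sup_n\|S_n\phi\|_\infty\le2\sum_k\|B_{k+1}\|\,\|S(k)\phi\|_\infty .$$
Since $\|B_k\|=2^{o(k)}$, this proves the first assertion.

Let $v_k$ be the vector of means of $S(k)\varphi$ on the intervals $I^{(k)}_\alpha$. By Lemma 2 applied to $\varphi'$, the norm $\|S(k)\varphi-v_k\|_\infty$ decays exponentially. So does $w_k=v_k-B_kv_{k-1}$, where $w_0=v_0$. Write $w_k=w_k^s+w_k^{cu}$, separating the stable component from the others, and put $h=\sum_kQ_k^{-1}w_k^{cu}$. The Oseledets constants grow subexponentially along the orbit. Hence this series converges, and
$$v_n-Q_nh=\sum_{k\le n}Q_{k,n}w_k^s-\sum_{k>n}Q_{n,k}^{-1}w_k^{cu}$$
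decays exponentially. So does $\|S(n)(\varphi-h)\|_\infty$. ∎

**Lemma 4.** *For every $\eta>0$ there are $L,c>0$ with the following property. For $N=2^a$, with $a$ outside a set of upper density less than $\eta$, and for almost every $x$:*

1. *an interval of length $1/N$ contains at most $L$ of the points $T^ix$, $0\le i<2N$;*
2. *the points $T^ix$, $0\le i<N$, come within $L/N$ of every $\beta\in D$ from both sides;*
3. *those numbers $N(\beta-T^ix)$, indexed by $\beta\in D$ and $0\le i<2N$, that lie in $[-L-1,L+1]$ are pairwise at least $c$ apart.*

*Proof.* Let $k$ be the first level with $\|Q_k\|\ge N/2$. By Lemma 1, we may assume that $\|B_{k-1}\|,\|B_k\|,\|B_{k+1}\|\le K(\eta)$. By (1), all floors at levels $k-2,\dots,k+1$ then have length comparable to $1/N$.

In $2N$ steps an orbit meets each floor of level $k+1$ at most once. In $N$ steps it traverses a whole tower of level $k-1$, so it meets every floor of level $k-2$. This proves 1 and 2.

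For 3, use the floors of level $k+1$. Each $\beta$ is an endpoint of a floor, and only boundedly many floors lie between $\beta$ and a relevant point $T^ix$. The position of $T^ix$ within its floor changes at most once for $0\le i<2N$. The change is a combination of the $\lambda_\alpha^{(k+1)}$ with bounded integer coefficients. Hence the difference of two of our numbers is $N\langle\lambda^{(k+1)},v\rangle$, with $v$ in a fixed finite subset of $\mathbb Z^d$. After discarding another set of small density by Lemma 1, all non-zero differences are at least $c$ in absolute value.

It remains to exclude $\beta-T^ix=\beta'-T^{i+j}x$ with $j>0$. The translation vector of $T$ is $\Omega\lambda$, where $\Omega$ is an antisymmetric integer matrix. Let $v$ count the visits of $T^ix,\dots,T^{i+j-1}x$ to the intervals $I_\alpha$. Then $\langle\Omega^tv,\lambda\rangle=\beta'-\beta$, so rational independence gives $|\Omega^tv|\le1$. But $v/j\to\lambda$ uniformly as $j\to\infty$, and $\Omega^t\lambda\ne0$. So $j$ is bounded in terms of $T$. For large $N$, the map $T^j$ is therefore a translation between $\beta$ and $T^ix$. A one-sided limit of $T^j$ at $\beta$ then equals $\beta'$, contradicting Keane's condition. ∎

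## 3. A counting lemma

Both main proofs use the fact that a crowded set contains many pairs at many scales.

**Lemma 5.** *Let $a_0<a_1$ be integers. Let $P\subset\mathbb R$ be finite, with distinct points more than $2^{a_0}$ apart, and suppose that $J$ intervals of length $2^{a_1}$ cover $P$. Suppose that $U_a\subset P$ meets every pair of points of $P$ whose distance is in $(2^a,2^{a+1}]$. Then*
$$\ln\frac{|P|}J\le\sum_{a_0\le a<a_1}\sqrt{12\,|U_a|/|P|}.$$

*Proof.* Put $R_a(z)=|P\cap[z-2^a,z+2^a]|$, and let $\mathbb E$ denote the average over $z\in P$. The sum of $1/R_a$ over the points of $P$ in any interval of length $2^a$ is at most $1$. This has three consequences.

First, $\mathbb E(1/R_{a_1})\le J/|P|$. By Jensen's inequality, $\mathbb E\ln R_{a_1}\ge\ln(|P|/J)$.

Second, exchanging the order of summation gives $\mathbb E(R_{a+1}/R_a)\le4$.

Third, if $z\notin U_a$, then all points counted by $R_{a+1}(z)-R_a(z)$ lie in $U_a$. Therefore
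$$\sum_{z\in P}\Big(1-\frac{R_a(z)}{R_{a+1}(z)}\Big)\le|U_a|+\sum_{z'\in U_a}\ \sum_{|z-z'|\le2^{a+1}}\frac1{R_{a+1}(z)}\le3|U_a|.$$

For $y\ge1$ we have $\ln y\le\sqrt{y(1-1/y)}$. By Cauchy–Schwarz, $\mathbb E\ln(R_{a+1}/R_a)\le\sqrt{12|U_a|/|P|}$. Sum over $a$ and use $R_{a_0}=1$. ∎

## 4. Proof of Theorem C

Fix $\varphi$ as in Theorem C. Given $t_0,\varepsilon,\kappa>0$, say that $x$ is *spreading at scale $N$* if the following holds for every $n\in(N,2N]$. There is $r\in(0,1/N]$ such that $T^n$ is a translation on $[x-r,x+r]$ and
$$\mathrm{Leb}\{z\in[x-r,x+r]:\ 2\varepsilon\le|S_n\varphi(z)-S_n\varphi(x)|\le t_0/2\}\ge\kappa r .$$

**Lemma 6.** *For all $t_0,\eta>0$ there are $\varepsilon\in(0,t_0/4)$ and $\kappa>0$ such that, for $a$ outside a set of upper density less than $\eta$, the points that are not spreading at scale $2^a$ have measure at most $\eta$.*

*Proof.* Take $N=2^a$ large and as in Lemma 4. Choose $c_0=c_0(\eta)\in(0,1)$ so that, outside a set of $x$ of measure $\eta/2$, all $T^ix$ with $0\le i<2N$ are at least $c_0/N$ from $D\cup\{0,1\}$. Fix such an $x$ and $n\in(N,2N]$. The constants below do not depend on $N,x,n$.

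*An analytic model.* Let $p$ run over the numbers $N(\beta-T^ix)$, where $0\le i<n$ and $\beta\in D$ is an endpoint of the interval containing $T^ix$. Let $C_{p,\tau}$ be the corresponding coefficients of $\varphi$. For real $|s|<c_0$, put
$$\Psi(s)=\frac nNs\int\varphi_0'+\sum_{p,\tau}C_{p,\tau}\Big[\xi_\tau\Big(\frac{|p-s|}N\Big)-\xi_\tau\Big(\frac{|p|}N\Big)\Big].$$
Then
$$|S_n\varphi(x+s/N)-S_n\varphi(x)-\Psi(s)|\le\int_{|z-x|\le1/N}\max_{j\le2N}\Big|S_j\Big(\varphi_0'-\int\varphi_0'\Big)(z)\Big|\,dz. \tag{3}$$
By the ergodic theorem, the integrand has $L^1$ norm $o(N)$. So the right side tends to zero in $L^1(dx)$.

*Compactness.* We claim that $\Psi=A\Theta$, where $A\ge1$ and $\Theta$ belongs to a fixed compact family $\mathcal F$ of holomorphic functions on $|s|<c_0$, all vanishing at $0$ and none identically zero. If $\varphi$ is bounded, this is clear, since $\Psi(s)=(n/N)s\int\varphi'$.

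Otherwise, let $\tau_*$ be the largest exponent with a non-zero coefficient. For certain constants $c'_\tau>0$,
$$N^{-\tau_*}\Psi''(s)=\sum_{p,\tau}c'_\tau C_{p,\tau}N^{\tau-\tau_*}\big(\operatorname{sgn}(p)(p-s)\big)^{-2-\tau}. \tag{4}$$
These functions extend holomorphically to the connected domain $\mathbb C\setminus\{s\in\mathbb R:|s|\ge c_0\}$. By Lemma 4(1), they are locally uniformly bounded there.

By Lemma 4(2), some $p_0\in[-L,L]$ has $C_{p_0,\tau_*}\ne0$. Evaluate (4) at $s=p_0+iy$. The term indexed by $(p_0,\tau_*)$ has size comparable to $y^{-2-\tau_*}$. The terms with $p\ne p_0$ have bounded sum, by Lemma 4(1) and (3). For fixed $y$, the remaining terms tend to zero as $N\to\infty$. So, for a fixed small $y>0$ and all large $N$, the value has modulus at least $1$.

By Montel's theorem, the functions (4) lie in a compact family that does not contain zero. Integrating twice gives $\Psi(s)=\Psi'(0)s+N^{\tau_*}\Psi_2(s)$, where $\Psi_2$ lies in a compact family of non-zero functions with $\Psi_2(0)=\Psi_2'(0)=0$. The claim follows with $A=\max(|\Psi'(0)|,N^{\tau_*})$.

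*Choice of radius.* Let $\mathfrak m(\rho)=\max_{|s|\le\rho}|\Psi(s)|$, taken over complex $s$. By the three circles theorem and the claim,
$$\frac{\mathfrak m(2\rho)}{\mathfrak m(\rho)}\le\frac{\mathfrak m(c_0/2)}{\mathfrak m(c_0/4)}\le C\qquad(0<\rho\le c_0/4).$$
Also, $\mathfrak m(c_0/4)\ge t_1$ for a constant $t_1\in(0,t_0/4]$. Choose $\rho\le c_0/4$ with $\mathfrak m(\rho)=t_1$.

The function $s\mapsto\Psi(\rho s)$ is bounded by $Ct_1$ on $|s|<2$ and has maximum modulus $t_1$ on the closed unit disc. Such functions form a compact family, and none vanishes identically on $[-1,1]$. So there are uniform $\varepsilon,\kappa>0$ such that $3\varepsilon\le|\Psi(\rho s)|\le t_1$ on a subset of $[-1,1]$ of measure at least $\kappa$.

For large $N$, the error in (3) is at most $\varepsilon$ outside a set of measure $\eta/2$. Take $r=\rho/N$. ∎

*Proof of Theorem C.* Suppose that $F$ is a bounded non-constant $T_\varphi$-invariant function. After convolution in $y$, we may assume that $F_x=F(x,\cdot)$ is continuous. We have $F_{T^nx}(\cdot+S_n\varphi(x))=F_x$. The group of periods of $F_x$ is therefore almost everywhere constant, and it is a proper closed subgroup of $\mathbb R$. Choose $t_0>0$ so that there is no period in $(0,t_0]$.

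Take $\theta$ from Lemma 2, fix $\theta'\in(\theta,1)$, and choose $\eta>0$ with
$$\sqrt{24}\,(\sqrt\eta+\eta)<(1-\theta')\ln2. \tag{5}$$
Let $\varepsilon,\kappa$ be given by Lemma 6.

The set $\{\varepsilon\le|t|\le t_0\}$ is compact and contains no period. So almost every $F_x$ has a neighbourhood in $C(\mathbb R)$, for locally uniform convergence, that is disjoint from its translates by all such $t$. By separability, there is a countable partition $(A_j)$ of $I$, modulo null sets, such that
$$z,\,T^nz\in A_j\quad\Longrightarrow\quad|S_n\varphi(z)|\notin[\varepsilon,t_0]. \tag{6}$$
By the Lebesgue density theorem, there are $r_0>0$ and a set $A^*$ of measure greater than $3/4$, contained in finitely many $A_j$, such that
$$\mathrm{Leb}([x-r,x+r]\setminus A_j)<\kappa r/2\qquad(x\in A^*\cap A_j,\ r\le r_0).$$
We deduce:

**(∗)** If $1/N\le r_0$, $n\in(N,2N]$, $x,T^nx\in A^*\cap A_j$ and $|S_n\varphi(x)|<\varepsilon$, then $x$ is not spreading at scale $N$.

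Indeed, otherwise the two density estimates would give a point $z$ violating (6).

Now let $K$ be large and put $P(x)=\{0\le i<2^K:T^ix\in A^*\}$. Colour $i\in P(x)$ by the pair consisting of the cell containing $T^ix$ and the integer $\lfloor S_i\varphi(x)/\varepsilon\rfloor$. By the ergodic theorem and Lemma 2, outside a set of $x$ of measure $o(1)$ we have $|P(x)|\ge2^{K-1}$, and there are $O(2^{\theta'K})$ colours.

Translate the colour classes far apart in $\mathbb R$ and apply Lemma 5 with $a_0=-1$ and $a_1=K$. When $2^{-a}\le r_0$, statement (∗) lets us take for $U_a$ the set of $i$ such that $T^ix$ is not spreading at scale $2^a$. For the boundedly many other $a$, take $U_a=P(x)$. We get
$$(1-\theta')K\ln2-O(1)\le\sum_{a<K}\sqrt{24\,|U_a|/2^K}.$$
Integrate in $x$. By Jensen's inequality and Lemma 6, the integral of the right side is at most $\sqrt{24}(\sqrt\eta+\eta+o(1))K$. This contradicts (5). ∎

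## 5. Proof of Theorem B

Inducing preserves ergodicity and non-ergodicity of the skew product, so we may assume that $\lambda=\lambda(\omega)\in\Delta$. Lemma 3 handles $h\in E_s$. Let $h\in\lambda^\perp\setminus E_s$, and put
$$h_k=Q_kh,\qquad \chi=\lim_k\tfrac1k\log|h_k|\in\{0,\chi_g,\dots,\chi_2\}.$$
None of the null sets of $\omega$ discarded below depends on $h$.

### 5.1 Independent digits

Choose $x\in I$ uniformly. For $k=0,\frac12,1,\dots$, let $x_k\in I^{(k)}_{\alpha_k}$ be the point below $x$ in the base of its level-$k$ tower. We call $\alpha_0,\alpha_{1/2},\dots,\alpha_N$ the *labels*.

Given the labels, a floor of level $N$ is specified by choosing, at each half-step, one of the passages of tower $\alpha_{k+1/2}$ through tower $\alpha_k$. Conditionally on the labels, these choices are independent and uniform. The point $x_N$ is independent of them and uniform in $I^{(N)}_{\alpha_N}$.

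For integers $k\ge1$, let $Y_k$ be the sum of $h$ along the orbit from $x_{k-1/2}$ to $x_{k-1}$. Let $Z_k$ be the sum from $x_k$ to $x_{k-1/2}$. From now on the labels are fixed, and **all estimates are uniform in the labels**.

The variables $Y_k,Z_k$ are all independent, and $Z_k$ is determined by a uniform choice among at least $b_k$ possibilities. Put $Z_{k,l}=Z_{k+1}+\dots+Z_l$. Since $|Y_k|,|Z_k|\le\|B_k\||h_{k-1}|$,
$$\sum_{k\le N}(|Y_k|+|Z_k|)\le2^{\chi N+o(N)}. \tag{7}$$

### 5.2 Fourier decay

**Proposition 7.** *For every compact $\mathcal T\subset\mathbb R\setminus\{0\}$ there is $\delta>0$ such that, for large $N$,*
$$\sup_{t\in\mathcal T}\big|\mathbb E\,e^{2\pi it(Y_1+\dots+Y_N)}\big|\le2^{-\delta N}.$$

*Proof.* We have $Y_k=\langle h_{k-1},v\rangle$, where $v$ counts the letters preceding a uniformly chosen occurrence of $\alpha_{k-1}$ in $\zeta^3(\alpha_{k-1/2})$. This word is a concatenation of blocks $\zeta^2(\beta)$, in which each $\beta$ occurs at least twice. The blocks share a prefix containing every letter. So the differences of possible vectors $v$ include all rows of the unimodular matrix of $\zeta^2$, and generate $\mathbb Z^d$. Consequently,
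$$|\mathbb E\,e^{2\pi itY_k}|\le1-c\operatorname{dist}(th_{k-1},\mathbb Z^d)^2 .$$
It suffices to find $\eta>0$ such that, for all large $N$ and all $t\in\mathcal T$,
$$\#\{0\le k<N:\operatorname{dist}(th_k,\mathbb Z^d)>\eta\}\ge\eta N. \tag{8}$$

*Case $\chi=0$.* For $R\in\mathbb N$, the set $\mathcal C_R(\omega)=\{v\in E_0(\omega):1/R\le|\partial v|\le R\}$ is compact by (R3). It misses $\mathbb Z^d$, because it lies in $\lambda^\perp\setminus\{0\}$. Again by (R3), for suitable $R$ the vector $th_k$ is within $o(1)$ of $\mathcal C_R(G^k\omega)$, uniformly in $t\in\mathcal T$. The ergodic theorem gives (8).

*Case $\chi>0$.* Fix $K$ and $\eta<1/(K+1)$. For $R\in\mathbb N$, let $\mathcal M_N$ be the set of last terms of sequences $v_0,\dots,v_N\in\mathbb Z^d$ such that

- $|v_0|\le R$, and $|v_k-B_kv_{k-1}|\le\|B_k\|$ for all $k$;
- $v_k=B_kv_{k-1}$ for all but at most $2\eta N+1$ of the indices with $\|B_k\|\le K$.

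This set is $\mathcal P_N$-measurable, and
$$|\mathcal M_N|\le(2R+1)^d\prod_{k\le N,\ \|B_k\|>K}(3\|B_k\|)^d\sum_{j\le2\eta N+1}\binom Nj(3K)^{dj}.$$
Choose $K$ large and then $\eta$ small. By the ergodic theorem, almost surely $|\mathcal M_N|\le2^{\chi_gN/4}$ for large $N$.

By (R1), for each $v\ne0$,
$$\mathbb P\big(|\langle\lambda(G^N\omega),v\rangle|\le1\mid\mathcal P_N\big)\le C/|v|.$$
Apply the Borel–Cantelli lemma. Almost surely, for every $R$ and all large $N$, no $v\in\mathcal M_N$ satisfies both $|v|\ge2^{\chi_gN/2}$ and $|\langle\lambda(G^N\omega),v\rangle|\le1$.

Suppose (8) fails, and let $v_k$ be an integer vector nearest to $th_k$. Then $v_N\in\mathcal M_N$, with $R$ depending only on $h$ and $\mathcal T$. For large $N$ we have $|v_N|\ge2^{\chi_gN/2}$. Since $h_N\perp\lambda(G^N\omega)$, we also have $|\langle\lambda(G^N\omega),v_N\rangle|\le1$. This is a contradiction. ∎

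### 5.3 Exponential separation

In §§5.3–5.4 we assume that $\chi=\chi_j$ with $2\le j\le g$. Let $e(\omega)$ be a measurably chosen unit vector in $E_j(\omega)$.

**Lemma 8.** *There is a constant $C$ such that, almost surely, for all large $n$,*
$$|\langle e(\omega),v\rangle|\ge2^{-Cn}\qquad\text{for all }v\in\mathbb Z_{\ge0}^d\text{ with }0<|v|\le2^n .$$

*Proof.* We use Euclidean norms in this proof. Let $W(\omega)$ be the span of the support of the conditional law of $e$ given $\mathcal P_0$. It is the smallest $\mathcal P_0$-measurable subspace that almost surely contains $e$.

The space $B_1W(\omega)$ is $\mathcal P_1$-measurable and contains $e(G\omega)$. So it contains $W(G\omega)$. The two dimensions have the same distribution, so $W(G\omega)=B_1W(\omega)$.

By (R1), almost surely $W\not\subset\lambda^\perp$. Take $w\in W$ with positive mean. By unique ergodicity, $Q_kw\in W(G^k\omega)$ has strictly positive entries for all large $k$. By stationarity, $W(\omega)$ itself almost surely contains a strictly positive vector. Hence, for all non-zero $v\in\mathbb Z^d_{\ge0}$,
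$$\big|\operatorname{proj}_{W(G^k\omega)}(Q_k^{-1})^tv\big|\ge c(\omega)/\|Q_k\|. \tag{9}$$

Fix $v$. Let $u_k$ be the unit vector in the direction of this projection, and put $X_k=|\langle u_k,e(G^k\omega)\rangle|$. The vector $u_k$ is $\mathcal P_k$-measurable. Define
$$\Lambda=\min_{u\in W,\,|u|=1}\mathbb E\big(|\langle u,e\rangle|\mid\mathcal P_0\big),\qquad \Gamma_p=\sup_{|u|=1}\Big||\langle u,e\rangle|-\mathbb E\big(|\langle u,e\rangle|\mid\mathcal P_p\big)\Big|.$$
By minimality of $W$, we have $\Lambda>0$ almost surely. Write $\mathbb E\Lambda=4\delta$. By martingale convergence and equicontinuity in $u$, we can fix $p$ with $\mathbb E\Gamma_p<\delta$.

Put $X_k'=\mathbb E(X_k\mid\mathcal P_{k+p})$. Then
$$|X_k-X'_k|\le\Gamma_p(G^k\omega),\qquad\mathbb E(X_k'\mid\mathcal P_k)\ge\Lambda(G^k\omega).$$
Along each residue class modulo $p$, the variables $X_k'-\mathbb E(X_k'\mid\mathcal P_k)$ are bounded martingale differences. By Azuma's inequality, their sum over $k<N$ is less than $-\delta N$ with probability $O(2^{-cN})$, uniformly in $v$.

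Take $N=C_1n$ with $C_1$ large. A union bound over $|v|\le2^n$, the Borel–Cantelli lemma and the ergodic theorem show the following. Almost surely, for large $n$ and all such $v$, we have $\sum_{k<N}X_k\ge\delta N$. So $X_k\ge\delta$ for some $k<C_1n$. By (9),
$$|\langle e(\omega),v\rangle|=|\langle Q_ke(\omega),(Q_k^{-1})^tv\rangle|\ge\frac{\delta\,c(\omega)}{\|Q_k\|\,\|Q_k^{-1}\|}\ge2^{-Cn}$$
for large $n$. ∎

### 5.4 Full entropy

For a finitely valued real random variable $X$, let $H_a(X)$ be the Shannon entropy of $\lfloor2^{-a}X\rfloor$. Put $H_a^w(X)=H_a(X)-H_{a+w}(X)$ for $w\in\mathbb N$. This is a conditional entropy, so it is non-negative and concave in the law of $X$. Translation changes it by at most $2$. Thus, for independent $X$ and $X'$,
$$H_a^w(X+X')\ge H_a^w(X)-2. \tag{10}$$

Given $p_0>0$, say that $X$ *has pairs at scale $a$* if its law dominates $p_0$ times a probability mixture of measures $\frac12(\delta_z+\delta_{z'})$ with $2^a<z'-z\le2^{a+1}$.

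**Lemma 9.** *There is an absolute constant $C_0$ with the following property. For all $p_0$ and $w$ there is $K$ such that, if $X$ is a sum of independent variables of which $K$ have pairs at scale $a$, then $H_a^w(X)\ge w-C_0$.*

*Proof.* Rescale so that $a=0$. For large $K$, with probability at least $1-1/w$, at least $4^w$ summands are drawn from their pair components. By concavity and (10), it suffices to consider $X=\sum_{i\le4^w}\epsilon_ir_i$, where $r_i\in(1,2]$ and the $\epsilon_i$ are independent fair bits.

By Sperner's theorem, each unit interval has probability at most $2^{-w}$. So $H_0(X)\ge w$. The variance of $2^{-w}X$ is at most $1$, so $H_w(X)=O(1)$. ∎

**Proposition 10.** $H_0(Z_{0,N})\ge\chi N-o(N)$.

*Proof.* Let $Z_n^*(\omega)$ denote $Z_{0,n}$ for the cocycle $e(\omega)$. Since $\chi$ is a simple exponent, $h_k/|h_k|$ is exponentially close to $\pm e(G^k\omega)$, and $|h_k|/|Q_ke(\omega)|$ has a positive limit. For fixed $n$ we have $\|Q_{k,k+n}\|=2^{o(k)}$. Therefore, for corresponding labels and choices,
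$$Z_{k,k+n}=\pm|h_k|\big(Z_n^*(G^k\omega)+o(1)\big)\qquad(k\to\infty). \tag{11}$$

**Step 1: a typical block has pairs at many scales.** By (2), we can choose $\delta\in(0,\chi)$ with $\mathbb E\log b_1>\chi+4\delta$. Call $\omega$ *$n$-good* if

- (i) $\big|\log|Q_ie(\omega)|-\chi i\big|\le\frac\delta4\max(i,n)$ for all $i\ge0$;
- (ii) $b_1\cdots b_n\ge2^{(\chi+4\delta)n}$;
- (iii) for all labels, $|Z_n^*|\le2^{(\chi+\delta)n}$, and distinct choices give values of $Z_n^*$ at least $2^{-Cn}$ apart.

For a suitable constant $C>\delta$, the probability of being $n$-good tends to $1$. Only the separation in (iii) needs comment. Fix the choices defining the $Y_i$. Two distinct choices for the $Z_i$ then give distinct floors of one tower. The two values differ by $\pm\langle e,v\rangle$, where $v$ counts the visits of the orbit segment between these floors. Here $v\in\mathbb Z^d_{\ge0}$ and $0<|v|\le\|Q_n\|$, so Lemma 8 applies.

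Fix a large $n$. Suppose that $G^k\omega$ is $n$-good and that $k$ is large in terms of $n$, $\omega$ and $h$. By (11), $Z_{k,k+n}$ is uniform on a set $P$ with $|P|\ge2^{(\chi+4\delta)n}$. Lemma 5 applies to $P$ with
$$a_0=\lfloor\log|h_k|-Cn\rfloor-1,\qquad a_1=\lfloor\log|h_k|-\delta n\rfloor,\qquad J=O(2^{(\chi+2\delta)n}).$$
For $U_a$, take the union of a maximal family of disjoint pairs at distance in $(2^a,2^{a+1}]$.

The sum in Lemma 5 has $O(n)$ terms and is at least $2\delta n\ln2-O(1)$. Hence there are $p_0,c_1>0$, depending only on $C$ and $\delta$, such that $|U_a|\ge p_0|P|$ for at least $c_1n$ values of $a$. For these values, $Z_{k,k+n}$ has pairs at scale $a$, and we say that the block $(k,k+n]$ *serves* $a$. In that case,
$$\delta n\le\log|h_k|-a\le Cn+2. \tag{12}$$

**Step 2: many scales are served by many disjoint blocks.** We claim that there is a non-random $c_2>0$ with the following property. For every $K$ and all large $N$, at least $c_2N$ integers $a\in[0,\chi N)$ are each served by $K$ disjoint blocks contained in $(0,N]$.

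First fix a large $n$. By the ergodic theorem and $\log|h_k|=\chi k+o(k)$, at least $N/2$ blocks of length $n$ in $(0,N]$ each serve at least $c_1n$ scales in $[0,\chi N)$. By (i) and (12), two blocks of length $n$ that serve the same scale start within $O(n)$ of each other. So blocks of length $n$ serve at least $2c_2N$ different scales, where $c_2$ depends only on $C,\delta,\chi$.

Next, suppose that $(k,k+n]$ and $(k',k'+n']$ serve the same scale, with $n'/n$ sufficiently large. By (12),
$$\log|h_{k'}|-\log|h_k|\ge\delta n'/2 .$$
If $k\le k'\le k+n$, then (i) bounds the left side by $(\chi+\delta)n+1$. If $k'\le k\le k'+n'$, then (i) bounds it by $\delta n'/4+1$. Both are impossible, so the blocks are disjoint.

Now use $R$ rapidly increasing lengths, where $R>2K\chi/c_2$. There are at least $2c_2NR$ pairs consisting of a length and a scale it serves. If fewer than $c_2N$ scales were served by $K$ or more lengths, there would be at most $c_2NR+K(\chi N+1)$ such pairs. This is too few, which proves the claim.

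By Lemma 9, for every fixed $w$ and all large $N$,
$$H_a^w(Z_{0,N})\ge w-C_0\quad\text{for at least $c_2N$ integers }a\in[0,\chi N). \tag{13}$$

**Step 3: a lower bound at almost all scales.** Define
$$\mathcal H_n(\omega)=\min_{\text{labels}}H_0(Z_n^*(\omega)),\qquad s=\operatorname*{ess\,inf}_\omega\ \liminf_n\frac{\mathcal H_n(\omega)}{\chi n}.$$
By (7), $0\le s\le1$. Fix a small $\varepsilon>0$, take $w$ large, and put $n=\lfloor(1-2\varepsilon)w/\chi\rfloor$. Consider the conditions
$$\|B_k\|\le2^{\varepsilon w},\qquad\mathcal H_n(G^k\omega)\ge(s-\varepsilon)\chi n,\qquad\max|Z_n^*(G^k\omega)|\le2^{\chi n+\varepsilon w}.$$
The density of indices $k$ that satisfy all three tends to $1$ as $w\to\infty$.

Apply Lemma 1 with $t_k=\log|h_k|$. For large $w$, then large $N$, and all but $\varepsilon N$ integers $a\in[0,\chi N)$, the index $k=k(a)$ satisfies these conditions and $k+n\le N$. We may also assume that the error in (11) is at most $1$.

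For such $a$ we have $2^a\le|h_k|\le2^{a+\varepsilon w}$. By (11), $\lfloor2^{-a}Z_{k,k+n}\rfloor$ determines $\lfloor Z_n^*(G^k\omega)\rfloor$ up to boundedly many possibilities. Also, $|Z_{k,k+n}|\le2^{a+w+1}$. Hence
$$H_a(Z_{k,k+n})\ge(s-\varepsilon)\chi n-O(1),\qquad H_{a+w}(Z_{k,k+n})=O(1).$$
For $w$ large, (10) now gives
$$H_a^w(Z_{0,N})\ge(s-4\varepsilon)w. \tag{14}$$

**Step 4: conclusion.** By telescoping,
$$H_0(Z_{0,N})\ge\frac1w\sum_{0\le a<\chi N}H_a^w(Z_{0,N}).$$
Use (13) on $\lceil c_2N\rceil$ scales, and (14) on the other non-exceptional scales. Let $N\to\infty$, then $w\to\infty$, then $\varepsilon\to0$. We obtain
$$\liminf_N\ \min_{\text{labels}}\frac{H_0(Z_{0,N})}{\chi N}\ge s+\frac{c_2}\chi(1-s). \tag{15}$$
This holds for almost every $\omega$ and every $h$ with exponent $\chi$. Taking $h=e(\omega)$ gives $s\ge s+(c_2/\chi)(1-s)$. So $s=1$, and (15) proves the proposition. ∎

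### 5.5 Ergodicity

We again allow $\chi=0$. Let $\mu_N$ and $\nu_N$ be the laws of $Z_{0,N}$ and $Y_1+\dots+Y_N$. Let $\rho$ be a Schwartz function with $\hat\rho\in C_c^\infty(\mathbb R\setminus\{0\})$. We claim that
$$\|\rho*\mu_N*\nu_N\|_1\to0\quad\text{uniformly in the labels}. \tag{16}$$

By Proposition 7, $|\hat\nu_N|\le2^{-\delta N}$ on the support of $\hat\rho$. Put $\varepsilon=\delta/2$. Call an interval $[i,i+1)$, $i\in\mathbb Z$, *heavy* if its $\mu_N$-mass exceeds $2^{-(\chi-\varepsilon)N}$. Let $p_N$ be the total mass of the heavy intervals. If $\chi=0$, then $p_N=0$. If $\chi>0$, then (7) gives
$$H_0(Z_{0,N})\le p_N(\chi-\varepsilon)N+(1-p_N)\chi N+o(N),$$
so $p_N\to0$ by Proposition 10.

Let $\mu_N'$ be $\mu_N$ with the heavy intervals removed. Then $\|\rho*\mu'_N\|_\infty\le C2^{-(\chi-\varepsilon)N}$ and $\|\rho*\mu_N'\|_1\le C$. By Plancherel's theorem,
$$\|\rho*\mu_N'*\nu_N\|_2\le C\,2^{-\delta N-(\chi-\varepsilon)N/2}.$$
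By Cauchy–Schwarz, the $L^1$ norm of this function on $|y|\le2^{(\chi+\varepsilon)N}$ is $O(2^{-\delta N/2})$. Its $L^1$ norm on the complement tends to zero, by (7) and integrability of $\rho$. The removed part contributes at most $p_N\|\rho\|_1$. This proves (16).

Let $F$ be a bounded $T_h$-invariant function. Let $u_{k,\alpha}(y)$ be the average of $F(\cdot,y)$ over $I^{(k)}_\alpha$. By invariance and §5.1, $u_{0,\alpha}$ is an average, over labels with $\alpha_0=\alpha$, of the functions $\mu_N*\nu_N*u_{N,\alpha_N}$. So (16) gives $\rho*u_{0,\alpha}=0$ for every $\rho$ as above. A bounded function whose Fourier transform is supported at $0$ is constant. Hence $u_{0,\alpha}$ is constant.

The same argument for $G^k\omega$ and $h_k$ shows that every $u_{k,\alpha}$ is constant. By invariance, the average of $F(\cdot,y)$ over any floor is independent of $y$. The floors generate the Borel sets, so $F$ is independent of $y$. Since $T$ is ergodic, $F$ is constant. Theorem B is proved. ∎

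## 6. Application to flows

Choose a transversal in $M'$ with endpoints on outgoing separatrices, parametrized by the local Hamiltonian. The return map is an IET $T$. Let $\varphi_f(x)$ be the integral of $f$ along the orbit of $x$ until its first return. Then $\varphi_f$ has mean zero, and $\Phi^f$ is a special flow over $T_{\varphi_f}$ [FU, §2.3; BFT, §2]. So $\Phi^f$ is ergodic exactly when $T_{\varphi_f}$ is. If $\varphi_f$ is a measurable coboundary, then so is $f$.

We recall the local distributions from [BFT, §2]. Near a saddle of multiplicity $n=m_\sigma$, number the sectors $l\pi/n\le\arg z\le(l+1)\pi/n$. Then $\mathfrak C^k_{\sigma,\ell}=\sum_{l\in\ell}\mathfrak C^k_{\sigma,l}$, where
$$\mathfrak C^k_{\sigma,l}(f)=\sum_{j=0}^ke^{i\pi l(2j-k)/n}\binom kj\,\mathfrak B\Big(\frac{n-1-j}n,\frac{n-1-k+j}n\Big)\,\partial_z^j\partial_{\bar z}^{k-j}(fV)(0),$$
$$\mathfrak B(a,b)=\frac{\pi e^{i\pi(b-a)/2}\,\Gamma(a+b-1)}{2^{a+b-2}\,\Gamma(a)\Gamma(b)},$$
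with the convention $\Gamma(0)=1$. The next computation is of the kind made in [FK]. We include it to obtain the regularity we need.

**Lemma 11.** *If $f\in C^{m-1}$, then $\varphi_f$ is a power-log cocycle. It is unbounded if some $\mathfrak C^k_{\sigma,\ell}(f)\ne0$. If $f\in C^m$, the derivative of its absolutely continuous part is tame.*

*Proof.* Orbit pieces away from the saddles contribute functions as smooth as $f$. In sector $l$, use the coordinate $w=(-1)^lz^n=u+is$, with $s\ge0$. Orbits are the lines $s=\text{const}$, and $s$ is the distance on the transversal to the relevant point of $D$. One passage through the sector contributes
$$n^{-2}\int_{-u_0}^{u_0}(fV)(e^{i\pi l/n}w^{1/n})\,|w|^{2/n-2}\,du .$$
Expand $fV$ in its Taylor polynomial of degree $n-2$.

The remainder contributes an integrand whose derivatives of order $j$ are $O(|w|^{1/n-1-j})$. This holds for $j\le1$ if $f\in C^{n-1}$, and for $j\le2$ if $f\in C^n$. Its integral therefore has first derivative $O(s^{1/n-1})$ and, in the second case, second derivative $O(s^{1/n-2})$. These are the required bounds.

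The Taylor term of degree $k$ gives an integrand $P(u,s)$ that is homogeneous of degree $-1-\tau$, where $\tau=(n-2-k)/n$. It is smooth on the closed upper half-plane minus the origin. If $\tau>0$, its integral is
$$s^{-\tau}\int_{\mathbb R}P(u,1)\,du-\int_{|u|>u_0}P(u,s)\,du,$$
and the last term is smooth up to $s=0$. If $\tau=0$, its integral has derivative $-\frac{u_0}s\big(P(u_0,s)+P(-u_0,s)\big)$. So it equals $-(P(1,0)+P(-1,0))\ln s$ plus a smooth function.

For $P=w^{-a}\bar w^{-b}$, the coefficient of $\xi_\tau(s)$ is $\mathfrak B(a,b)$. This follows from Cauchy's beta integral when $\tau>0$, and from the reflection formula when $\tau=0$. Hence the coefficient of $\xi_\tau(s)$ in the passage integral is $\mathfrak C^k_{\sigma,l}(f)/(n^2k!)$.

Orbits on one side of a point of $D$ pass through the sectors of one chain $\ell$, and every chain in $M'$ occurs in this way. Summing over the chain proves the lemma. ∎

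*Proof of Theorem A.* Part 2 follows from Lemma 11 and Theorem C.

For part 1, suppose that $\Phi^f$ is not ergodic. By Theorem C, $\varphi_f$ is absolutely continuous on each $I_\alpha$ and $\int\varphi_f'=0$. By Lemmas 11 and 3, there is a step cocycle $h$ such that $\varphi_f-h$ has uniformly bounded Birkhoff sums. A cocycle $\phi$ with this property equals $u-u\circ T$, where $u=\limsup_nS_n\phi$ is bounded. So $h$ has mean zero and $T_h$ is not ergodic. By Theorem B, $h$ has uniformly bounded Birkhoff sums. Hence so does $\varphi_f$, and it is a coboundary. ∎

*Proof of the Corollary.* If $f\in\mathcal K$ vanishes at all saddles, then $\Phi^f$ is reducible by [FU, Theorem 1.2].

Conversely, suppose that $\Phi^f$ is not ergodic. By Theorem A and its proof, $f$ vanishes at all saddles and $\varphi_f$ has uniformly bounded Birkhoff sums. In [FU], $\mathcal K$ is the kernel of $f\mapsto\mathfrak h(\varphi_f)$. The correction $\mathfrak h(\varphi_f)$ is an unstable vector, and the normalized $L^1$ norms of $S(k)(\varphi_f-\mathfrak h(\varphi_f))$ grow subexponentially [FU, Theorem 6.1 and Corollary 6.2]. Bounded Birkhoff sums therefore force $\mathfrak h(\varphi_f)=0$, so $f\in\mathcal K$. ∎
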